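\documentclass[11pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\E}{\mathop{\mathrm{E}}\nolimits}
\newcommand{\Var}{\mathop{\mathrm{Var}}\nolimits}
\newcommand{\Cov}{\mathop{\mathrm{Cov}}\nolimits}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Noise}{\mathrm{Noise}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Nop}{\mathsf{N}}

\title{Almost-linear mass estimation and counting\\ with subcube conditional samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
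\maketitle

\begin{abstract}
A subcube conditional oracle samples a distribution over $\{0,1\}^n$ after pinning any set of coordinates. This is the access provided by a sampler for a self-reducible problem. Since the work of Jerrum, Valiant and Vazirani (1986), such an oracle has been used to estimate the mass of an element, and hence to count, through the chain rule. That costs $O(n^2/\eps^2)$ samples, which is optimal when only prefixes can be pinned (Adar, 2025). For general subcubes, the lower bound observed by Adar, Fischer and Levi (2025) is only about $n$.

We close this gap. For every distribution, $(n/\eps^2)^{1+o(1)}$ subcube samples, drawn in three rounds, estimate the mass of a typical element within a factor of $1\pm\eps$. We also show that $\Omega(n/\eps^2)$ samples are necessary.

It follows that approximate counting reduces to $(n/\eps^2)^{1+o(1)}$ sampler calls for every problem that is closed under pinning, with no need for a temperature parameter or for any bound on correlations or marginals. Another consequence is that every label-invariant property can be tested with $n^{2+o(1)}$ subcube samples.
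\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In the conditional sampling model \cite{CFGM16,CRS15}, an algorithm names a subset of the domain and receives a sample of an unknown distribution $\mu$ conditioned on that subset. Many algorithms in this model rest on one primitive: given an element $x$, approximate $\mu(x)$ multiplicatively. Adar, Fischer and Levi \cite{AFL25} settled the dependence of this task on the domain size when arbitrary subsets are allowed. For the domain $\{0,1\}^n$ it is $\Theta(\log n)$.

Their algorithm conditions on random subsets of the whole domain, which actual samplers rarely support. Samplers much more often support \emph{pinning}, that is, fixing the values of some coordinates. This restriction is the subcube model \cite{CRS15,BC18}. It is shown in \cite{AFL25} that mass estimation needs $\tilde\Omega(n)$ samples there, which limits how far the older algorithms can be improved. The best published upper bound is $O(n^2/\eps^2)$ \cite{Ada25}.

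The same question predates distribution testing. If $\mu$ is proportional to a known weight function $W$, then the partition function is $W(x)/\mu(x)$. The counting-to-sampling reduction of Jerrum, Valiant and Vazirani \cite{JVV86} estimates $\mu(x)$ as a product of $n$ conditional marginals. In the analysis of Dyer and Frieze \cite{DF91}, each factor takes $O(n/\eps^2)$ samples. Simulated annealing brings the total down to nearly linear \cite{SVV09}, but it needs samplers for a family of other distributions, one for each temperature.

We show that pinning alone is enough for an almost-linear bound.

\subsection{Summary of our results}

In the table, an exponent of $1+o(1)$ means that the exponent $1+\gamma$ is achieved for every fixed $\gamma>0$.

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Task & Previous upper bound & Our upper bound & Lower bound\\ \hline
Estimate $(1\pm\eps)\mu(x)$ & $O(n^2/\eps^2)$ \cite{Ada25} & $(n/\eps^2)^{1+o(1)}$ & $\Omega(n/\eps^2)$ (here)\\ \hline
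Count within $1\pm\eps$ & $O(n^2/\eps^2)$ \cite{JVV86,DF91} & $(n/\eps^2)^{1+o(1)}$ & \\ \hline
Label-invariant testing, & $O(n^3)$, using \cite{Ada25} & $n^{2+o(1)}$ & $\Omega(n)$ \cite{AFL25}\\
fixed $\eps$ & & & (worst property)\\ \hline
\end{tabular}
\end{center}

\paragraph{Mass estimation} Our main result holds for every distribution. Hard constraints, arbitrarily small marginals and phase transitions are all allowed.

\begin{theorem}[Informal statement of Theorems \ref{th:main} and \ref{th:lower}]
For $x\sim\mu$, the mass $\mu(x)$ can be estimated within a factor of $1\pm\eps$ from $(n/\eps^2)^{1+o(1)}$ subcube samples, and $\Omega(n/\eps^2)$ samples are necessary.
\end{theorem}

With prefix conditions the same task needs $\Omega(n^2/\eps^2)$ samples \cite{Ada25}. The freedom to choose which coordinates to pin is thus worth a factor of almost $n$.

\paragraph{Counting from sampling} The estimator can replace the classical reduction wherever a sampler for all pinnings is available.

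\begin{theorem}[Informal statement of Theorem \ref{th:count}]
The sum of any nonnegative function $W$ on $\{0,1\}^n$ can be approximated within a factor of $1\pm\eps$ using one evaluation of $W$ and $(n/\eps^2)^{1+o(1)}$ calls to an approximate sampler for its pinnings.
\end{theorem}

\paragraph{Histograms and label-invariant properties} As in \cite{CFGM16,AFL25}, a mass estimator yields a universal tester.

\begin{theorem}[Informal statement of Theorem \ref{th:hist}]
A distribution over $\{0,1\}^n$ can be learned up to relabeling, and any label-invariant property of it can be $\eps$-tested, using $(n^2/\eps^5)^{1+o(1)}$ subcube samples.
\end{theorem}

Our bounds count oracle calls. Each call returns $n$ bits, so we do not obtain subquadratic running time. Our lower bound concerns mass estimation, and does not cover counting algorithms that evaluate $W$ at many points. We also leave open whether the factor $(n/\eps^2)^{o(1)}$ can be made polylogarithmic.

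\subsection{Related work}

Mass estimators based on the chain rule appear in \cite{CFGM16,KMP25,Ada25}. They use only prefix conditions. Pinning random sets of coordinates is central to the uniformity tester of \cite{CCKLW21}. Price, Tian, Xun and Zhu \cite{PTXZ26} use multilevel Monte Carlo for distance estimation with prefix samples.

On the counting side, see \cite{GLYYZ26} for recent bounds on annealing. The works \cite{AFFGW25,CCLZ26} count in subquadratic \emph{time} for specific spin systems, using correlation decay or local perfect samplers. We are not aware of a published subquadratic bound on the number of subcube samples for general distributions.

Several of our tools come from elsewhere. The starting formula \eqref{eq:area} is a pointwise form of the area theorem of coding theory \cite{AKB04}. Lemma \ref{lem:pin} is a version of the pinning lemma \cite{Mon08,RT12}, and Lemma \ref{lem:loo} is a standard leave-one-out bound in the spirit of \cite{BE02}. The exchangeability of $x$ with a posterior sample is the Nishimori identity \cite{Nis01}. Polynomials in the noise operator are used for tolerant junta testing in \cite{NP24,CPS25}. We also use randomized multilevel estimators \cite{Gil08,RG15} and linear secret sharing \cite{Mas93}. The new ingredients are the design of Section \ref{sec:design}, with its matching control variate, and the estimator for pinned coordinates in Section \ref{sec:K}.

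\section{Overview}

\subsection{Technical overview}

This subsection is informal, and treats $\eps$ as a constant.

\subsubsection*{Averaging the chain rule}

Let $f(S)$ be the logarithm of the probability that a sample agrees with $x$ on $S$. We want $f([n])-f(\emptyset)$. The chain rule follows one path from $\emptyset$ to $[n]$, and each sample is used for one step of it. But a sample pinned on $S$ carries information about all the increments $f(S\cup i)-f(S)$. Let $G(S)$ be their sum. If $S_t$ contains each coordinate independently with probability $t$, then
\begin{equation}\label{eq:area}
\ln\mu(x)=\int_0^1\frac{\E[G(S_t)]}{1-t}\,dt .
\end{equation}
For typical $x$ and $S$, the noise in measuring $G(S)$ has variance about $n$, which we can afford. The obstacle is that $G(S)$ itself varies with $S$. For example, take a direct sum of $n^{1/3}$ random linear codes of length $n^{2/3}$, with evenly spread rates. At every density some code is at its decoding threshold, so $G$ fluctuates by about $n^{2/3}$.

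\subsubsection*{Degree against frequency}

Expand $f$ in the $t$-biased Fourier basis, and then take a Fourier transform in $t$. Each component now has a degree $d$ and a frequency $\omega$. Passing from $f$ to $G$ essentially multiplies a component by $\ii\omega$. Passing from $f$ to the Laplacian $\Nop f$ multiplies it by $d$. Unlike $G$, the Laplacian has second moment about $n$ for every $\mu$, on average over $x$ and $t$.

Fix a small power $R$ of $n$. We cancel the components with $|\omega|\le dR^4$ by a control variate, which is built from values of $\Nop f$ with coefficients of total size about $R^5$. Plain Monte Carlo handles this part.

For the other components we give up independent sampling. We evaluate $G$ on \emph{every} set of a small weighted family, which we call the design. Its sets are unions of random blocks of coordinates of geometrically decreasing sizes, arranged as the digits of several binary counters. A component of degree $d$ is nearly a constant-degree polynomial in the small digits. Each monomial misses half of the counters, and those counters average out any fast oscillation in $t$. Only low-order moments matter, so Carath\'eodory's theorem reduces the design to $n^{1+o(1)}$ sets.

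\subsubsection*{Measuring pinned coordinates}

The Laplacian involves $f(S)-f(S\setminus i)$ for every $i\in S$, and a sample pinned on $S$ does not reveal these. We first replace $x$ by a sample $Y$ pinned on $S$. The effect of this replacement involves only free coordinates, so it can be measured.

Next we pin more coordinates of $Y$, in batches of doubling density $a$. On average over $Y$, a batch changes the $i$th term by a Kullback--Leibler divergence. This quantity is of second order, and can be estimated with second moment about $a$. It has also been smoothed at scale $a$, so we can extrapolate it from noisy copies of $S$, in which an $a/R$ fraction of the pinned coordinates are free. The factors $a$ and $R/a$ cancel up to $R$. Finally, $Y$ is independent of $S$, which makes the terms of different coordinates exactly uncorrelated.

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up notation and three standard lemmas. Section \ref{sec:alg} gives the algorithm and derives the main theorem from five lemmas, which are proved in Sections \ref{sec:design}, \ref{sec:forward} and \ref{sec:K}. Section \ref{sec:apps} contains the applications and Section \ref{sec:lower} the lower bound.

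\section{Preliminaries}\label{sec:prelim}

\subsection{The oracle and the task}

\begin{definition}[Subcube oracle]
Let $\mu$ be a distribution over $\{0,1\}^n$. For $y$ in its support and $S\subseteq[n]$, let $\mu^{y,S}$ be $\mu$ conditioned on agreeing with $y$ on $S$. A \emph{query} specifies $S$ and $y_S$, and returns a fresh sample from $\mu^{y,S}$.
\end{definition}

Our algorithm only pins restrictions of $x$ or of earlier samples, so it never conditions on a null event.

\begin{definition}[$(\eps,c)$-estimation, as in \cite{Ada25}]
An algorithm performs \emph{$(\eps,c)$-estimation} if for every $\mu$ there is a set of mass at least $1-c$ such that, on every $x$ in this set, its output lies in $(1\pm\eps)\mu(x)$ with probability at least $2/3$.
\end{definition}

In \cite{AFL25} only the lightest elements may be excluded. With subcubes that would take exponentially many queries. Indeed, spread half of the mass over the $n$ neighbors of $x$, and the rest over all other points, including $x$. Doubling the weight of $x$ then changes the answer to any query by $O(n2^{-n})$ in total variation.

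\subsection{Paper-specific notation}

\paragraph{Parameters} Throughout, $h\ge 11$ is a fixed integer and $r=20h$. The number $R$ is a power of two, large enough in terms of $h$, and $M=R^h$ is at least $n$. In particular $R^{-r}=M^{-20}$. Constants $C$ and $O(\cdot)$ may depend on $h$. We write $a\lesssim b$ for $a\le(C\ln M)^Cb$. We set $I=[\frac14,\frac34]$. Unless stated otherwise, $x$ is drawn from $\mu$ independently of the algorithm's coins, and expectations include this draw.

\paragraph{Functions of sets} We write $s_i=\one[i\in S]$ and $\partial_ig(S)=g(S\cup i)-g(S\setminus i)$. Under $\pi_t$, the bits $s_i$ are independent with mean $t$. Let $\sigma_t=\sqrt{t(1-t)}$. The functions $\phi_A^t(S)=\prod_{i\in A}(s_i-t)/\sigma_t$ form an orthonormal basis of $L^2(\pi_t)$, and the coefficients of $g$ in it are $\hat g_t(A)=\sigma_t^{|A|}\E_{\pi_t}[\partial_Ag]$, where $\partial_A=\prod_{i\in A}\partial_i$; see \cite{OD14}. The \emph{Laplacian}
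\[
\Nop_tg(S)=\sum_i(s_i-t)\,\partial_ig(S)
\]
multiplies $\hat g_t(A)$ by $|A|$. A \emph{random pinning} is a pair $(t,S)$, independent of $x$, with $t$ uniform in $I$ and $S\sim\pi_t$.

\paragraph{Marginals} For $v\in\{0,1\}$ define
\[
m_{i,v}(y,S)=\Pr_{z\sim\mu^{y,S\setminus i}}[z_i=v],\qquad p_i(y,S)=m_{i,y_i}(y,S),\qquad f_y(S)=\ln\Pr_{z\sim\mu}[z_S=y_S].
\]
Then $\partial_if_y=\ln p_i(y,\cdot)$. We abbreviate $f=f_x$. For every fixed $S$ we have $\E[1/p_i(x,S)]\le2$, so each fixed moment of $\ln p_i(x,S)$ is $O(1)$. Also $|f|\le B:=\ln(1/\mu(x))$. Since $\Pr[B>n+a]\le e^{-a}$, we have $\E[B^2]=O(n^2)$.

\paragraph{The quantities that we measure} With $Y\sim\mu^{x,S}$, let
\begin{align*}
G(y,S)&=\sum_{i\notin S}\ln p_i(y,S), & H(S)&=\E_Y[G(Y,S)],\\
D(S)&=G(x,S)-H(S), & K_t(S)&=\E_Y[\Nop_tf_Y(S)].
\end{align*}
We have $\Nop_tf_y(S)=(1-t)\sum_{i\in S}\ln p_i(y,S)-tG(y,S)$, and the sum over $i\in S$ depends only on $y_S$. Therefore
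\begin{equation}\label{eq:split}
\Nop_tf=K_t-tD,\qquad\qquad \sum_i\partial_if=\frac{G(x,\cdot)+\Nop_tf}{1-t}.
\end{equation}

\subsection{Technical lemmas}

Let $\Noise(S;t\to t',u)$ be the law of a random set $S'$ that contains each $i$ independently with probability $t'+e^{-u}\sigma_{t'}(s_i-t)/\sigma_t$. Let $L(t)=\frac12\ln\frac t{1-t}$. Its derivative is at least $2$ everywhere, and at most $3$ on $I$.

\begin{lemma}[Noise]\label{lem:noise}
If $u\ge|L(t')-L(t)|$, then $\Noise(S;t\to t',u)$ is well defined, it maps $\pi_t$ to $\pi_{t'}$, and
\[
\E[g(S')\mid S]=\sum_Ae^{-u|A|}\,\hat g_{t'}(A)\,\phi_A^t(S).
\]
If $t'>t$ and $u=L(t')-L(t)+u'$, then $\Pr[i\notin S'\mid s_i]\ge(1-t')(1-e^{-u'})$. For $u'=0$, the set $S'$ is obtained from $S$ by adding every other coordinate independently with probability $(t'-t)/(1-t)$.
\end{lemma}
\begin{proof}
We have $\Pr[i\notin S'\mid s_i=1]=(1-t')(1-e^{L(t')-L(t)-u})$ and $\Pr[i\in S'\mid s_i=0]=t'(1-e^{L(t)-L(t')-u})$. By definition, $\E[\phi^{t'}_{\{i\}}(S')\mid S]=e^{-u}\phi^t_{\{i\}}(S)$. All the claims follow from these formulas and independence.
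\end{proof}

For a convex differentiable $\psi$, let $\Br_\psi(p',p)=\psi(p')-\psi(p)-\psi'(p)(p'-p)\ge0$.

\begin{lemma}[Pinning]\label{lem:pin}
Let $\psi:[0,1]\to\mathbb R$ be convex and differentiable, with $\max\psi-\min\psi\le\Omega_\psi$. Fix $i$ and $v$, and write $m(S)=m_{i,v}(x,S)$.
\begin{enumerate}[label=(\alph*)]
\item For a random pinning, $\sum_{k\ne i}\E[\Br_\psi(m(S\cup k),m(S\setminus k))]\le2\Omega_\psi$.
\item Let $0<a\le\frac1{16}$, let $t$ be uniform in $I$, and let $T\subseteq T'$ be independent of $x$, with laws $\pi_{t+a}$ and $\pi_{t+2a}$ given $t$. Then $\E[\Br_\psi(m(T'),m(T))]\le2a\,\Omega_\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $T\subseteq T'$ we have $\E[m(T')\mid x_{T\setminus i}]=m(T)$. Hence $\E[\Br_\psi(m(T'),m(T))]=\E[\psi(m(T'))]-\E[\psi(m(T))]$. So $\Psi(t)=\E_{x,\,S\sim\pi_t}[\psi(m(S))]$ is nondecreasing, and grows by at most $\Omega_\psi$ in total. By Russo's formula, the sum in (a) is the average of $\Psi'$ over $I$. The expectation in (b) is the average of $\Psi(t+2a)-\Psi(t+a)$ over $I$.
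\end{proof}

\begin{lemma}[Leave one out]\label{lem:loo}
If each $g_i(S)$ does not depend on $s_i$, then under $\pi_t$,
\[
\E\Big[\Big(\sum_i(s_i-t)g_i\Big)^2\Big]\le\sum_i\E[g_i^2]+\sum_{i\ne k}\E[(\partial_kg_i)^2].
\]
\end{lemma}
\begin{proof}
The $i$th diagonal term equals $\sigma_t^2\E[g_i^2]$. For $i\neq k$, averaging first over $s_i$ and $s_k$ shows that the cross term equals $\sigma_t^4\E[\partial_kg_i\cdot\partial_ig_k]$. Now use $2ab\le a^2+b^2$.
\end{proof}

\section{Our algorithm}\label{sec:alg}

\begin{theorem}\label{th:main}
For every $\gamma>0$ there is an algorithm that receives $0<\eps<1$, an element $x$ of the support of $\mu$, and subcube access to $\mu$. It makes $O_\gamma\big((n/\eps^2)^{1+\gamma}\big)$ queries in expectation, in three rounds of adaptivity, and its output $\hat\ell$ satisfies
\[
\E_{x\sim\mu}\big[(\hat\ell-\ln\mu(x))^2\big]\le\eps^2 .
\]
\end{theorem}

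\begin{corollary}
The $(\eps,c)$-estimation task can be solved with $O_\gamma\big((n/(\eps^2c))^{1+\gamma}\big)$ expected queries.
\end{corollary}
\begin{proof}
Run the algorithm with mean squared error $\eps^2c/12$ and return $e^{\hat\ell}$. Outside a set of mass at most $c$, the mean squared error given $x$ is at most $\eps^2/12$. For such $x$, we have $|\hat\ell-\ln\mu(x)|\le\eps/2$ with probability at least $2/3$.
\end{proof}

\subsection{The components}

Give the coordinates independent uniform \emph{labels} $\lambda_1,\dots,\lambda_n\in[0,1]$. For a set $F\subseteq[0,1]$ of Lebesgue measure $t_F$, let
\[
S_F=\{i:\lambda_i\in F\},\qquad v_F=(\one_F-t_F)/\sigma_{t_F}.
\]
Then $S_F\sim\pi_{t_F}$. The function $v_F\in L^2[0,1]$ has mean zero and norm one, and $\phi_A^{t_F}(S_F)=\prod_{i\in A}v_F(\lambda_i)$. Let $\delta=1/(40rR^{h+1})$.

The first two lemmas are proved in Section \ref{sec:design}. We write $\Phi[\cdot]$ for the average over $F\sim\Phi$.

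\begin{lemma}[The design]\label{lem:design}
For every offset $\theta\in[0,\delta)$ there is a finitely supported distribution $\Phi$ over sets $F\subseteq[0,1]$ with $t_F\in[\frac15,\frac56]$, which has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The measure $t_F$ lies on the grid $\theta+\delta\mathbb Z$. Every grid point has probability at most $20\delta/11$, with equality for the points in $[0.26,0.74]$.
\item For every $1\le\ell\le h$, the support splits into $\lesssim R^\ell$ \emph{strata}. Each stratum has a set $F_0$ such that all its members satisfy $F\supseteq F_0$ and $t_F-t_{F_0}\le R^{-\ell}$.
\item If $d\ge1$ and $dR^4\le|\omega|\le\pi/\delta$, then $\big\|\Phi[e^{\ii\omega t_F}v_F^{\otimes d}]\big\|_{L^2([0,1]^d)}\lesssim M^{-20}$.
\end{enumerate}
\end{lemma}

We draw $\theta$ uniformly from $[0,\delta)$. By (a), the variable $t_F$ then has density at most $2$.

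Fix a smooth function $\chi$, supported in $(0.3,0.7)$ and equal to $1$ on $[\frac13,\frac23]$. Our intermediate goal is to estimate
\[
\Theta=-\Phi[\chi'(t_F)f(S_F)],
\]
which compares $f$ at densities above $\frac23$ with $f$ at densities below $\frac13$.

Define finite-difference coefficients $c_0,\dots,c_r$ by $\sum_qc_qz^q=\sum_{j=1}^r(-1)^{j+1}(z-1)^j/j$. Let $u_0=M^{-21}$, $u_1=20\ln M$ and $\eta_u=\min\{u,1\}/R^5$. Writing $t_q=t_F+q\eta_u$, our control variate is
\[
\mathcal C(F)=\int_{u_0}^{u_1}\frac{du}{\eta_u}\sum_{q=0}^rc_q\,\chi(t_q)\,\E_{S'\sim\Noise(S_F;\,t_F\to t_q,\,u)}[\Nop_{t_q}f(S')].
\]
Here and below, terms in which $\chi$ vanishes are omitted. In the others we have $t_F,t_q\in I$ and $|t_q-t_F|\le u/3$, so the noise is well defined. Note that $J:=\int_{u_0}^{u_1}du/\eta_u\lesssim R^5$.

\begin{lemma}[The main identity]\label{lem:identity}
We have $\E[(\Theta-\Theta')^2]\lesssim1/M$, where
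\[
\Theta'=\Phi\left[\frac{\chi(t_F)}{1-t_F}\Big(H(S_F)+D(S_F)+\frac{\Nop_{t_F}f(S_F)}{2t_F}\Big)-\mathcal C(F)\right].
\]
\end{lemma}

Of the terms in $\Theta'$, only $H$ is too variable for independent sampling. The next lemma, proved in Section \ref{sec:forward}, averages it over the design.

\begin{lemma}[\textsf{Average-$H$}]\label{lem:H}
With $\lesssim MR$ queries, one can estimate $\Phi\big[\frac{\chi(t_F)}{1-t_F}H(S_F)\big]$ with mean squared error $\lesssim n/M$.
\end{lemma}

\begin{definition}[$V$-estimator]
A \emph{$V$-estimator} of a quantity $Q(x,t,S)$ is a procedure that receives $x$, $t\in I$ and $S$, and makes $\lesssim1$ queries in expectation on every input. For a random pinning, its output $\hat Q$ satisfies
\[
\E[\hat Q^2]\lesssim V,\qquad \E\big[(\E[\hat Q\mid x,t,S]-Q)^2\big]\lesssim M^{-6}.
\]
\end{definition}

The last two lemmas are proved in Sections \ref{sec:forward} and \ref{sec:K}, respectively.

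\begin{lemma}[\textsf{Estimate-$D$}]\label{lem:D}
There is an $n$-estimator $\hat D$ of $D(S)$.
\end{lemma}

\begin{lemma}[\textsf{Estimate-$K$}]\label{lem:K}
There is an $nR$-estimator $\hat K$ of $K_t(S)$.
\end{lemma}

By \eqref{eq:split}, $\hat\Nop=\hat K-t\hat D$ is an $nR$-estimator of $\Nop_tf(S)$.

\subsection{Estimating $\Theta$}

\begin{algo}[\textsf{Estimate-$\Theta$}]\label{alg:theta}~
\begin{enumerate}
\item Draw the offset $\theta$ and the labels.
\item Run \textsf{Average-$H$}.
\item Perform $MR^{11}$ trials. In each, draw $F\sim\Phi$, draw $u\in[u_0,u_1]$ with density $1/(J\eta_u)$, and draw $S'_q\sim\Noise(S_F;t_F\to t_q,u)$ for $0\le q\le r$. The value of the trial is
\[
\frac{\chi(t_F)}{1-t_F}\Big(\hat D(t_F,S_F)+\frac{\hat\Nop(t_F,S_F)}{2t_F}\Big)-J\sum_{q=0}^rc_q\,\chi(t_q)\,\hat\Nop(t_q,S'_q).
\]
\item Return the result of Step 2 plus the average of the trials.
\end{enumerate}
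\end{algo}

\begin{lemma}\label{lem:theta}
Algorithm \ref{alg:theta} makes $\lesssim MR^{11}$ queries in expectation, and its output $\hat\Theta$ satisfies $\E[(\hat\Theta-\Theta)^2]\lesssim n/M$.
\end{lemma}
\begin{proof}
The cost is immediate. Every call in a trial is made on a pair $(t,S)$ that is independent of $x$. In this pair $S\sim\pi_t$, the variable $t$ has density at most $2$, and the call is made only when $t\in I$. So the guarantees for a random pinning apply to it. The coefficients of the calls are $\lesssim R^5$, and hence a trial has second moment $\lesssim nR^{11}$.

Given $x$, $\theta$ and the labels, the trials are independent and identically distributed. The expected conditional variance of their average is therefore $\lesssim n/M$. If the estimators were unbiased, the conditional mean of a trial would be exactly $\Theta'$ without its $H$ term. By Jensen's inequality, the actual conditional mean differs from this by $\lesssim R^{10}M^{-6}\le1/M$ in mean square. Lemmas \ref{lem:identity} and \ref{lem:H} complete the proof.
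\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

We encode $\mu$ so that, apart from a known term, $f$ changes only at densities between $\frac13$ and $\frac23$.

Let $k=\lceil100\ln M\rceil$, and draw $b_1,\dots,b_{2k}$ uniformly from $\mathbb F_2^k$. To encode a bit, draw a uniform $\xi\in\mathbb F_2^k$ whose first entry is that bit, and output the \emph{block} of $2k$ \emph{shares} $\langle b_j,\xi\rangle$. Let $\mu^*$ be the distribution obtained by encoding each coordinate of a sample of $\mu$ independently. The algorithm encodes $x$ itself, and obtains $x^*\sim\mu^*$.

Call a set of positions in a block \emph{authorized} if its vectors span the first unit vector, and let $\mathrm{rk}$ be the rank of these vectors. The shares in an authorized set determine the bit, and given the bit they are uniform over $2^{\mathrm{rk}-1}$ values. The shares in any other set are uniform over $2^{\mathrm{rk}}$ values, independently of the bit. For a set $S$ of positions, let $\mathrm{auth}(S)\subseteq[n]$ consist of the blocks in which $S$ is authorized. There are two consequences.
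\begin{itemize}
\item A query to $\mu^*$ is simulated by one query to $\mu$. We pin $\mathrm{auth}(S)$ to the decoded bits, and then complete each block at random.
\item The function $f^*$ associated with $\mu^*$ and $x^*$ is $f^*(S)=f(\mathrm{auth}(S))+f^0(S)$, where $f^0$ can be computed from the ranks.
\end{itemize}

A fixed set of $j$ positions is authorized with probability at most $2^{j-k}$, and fails to span $\mathbb F_2^k$ with probability at most $2^{k-j}$. Let $S\sim\pi_t$. For $t\le\frac13$, a block is authorized with probability at most $((1+t)^2/2)^k\le(8/9)^k\le M^{-11}$. For $t\ge\frac23$, it is unauthorized with probability at most $(2(1-t/2)^2)^k\le(8/9)^k$. So whenever $\chi'(t)\ne0$, we have $f(\mathrm{auth}(S))=\one[t>\frac12]\ln\mu(x)$, except on an event that is independent of $x$ and has probability at most $nM^{-11}$.

Let $\beta=-\Phi\big[\chi'(t_F)\one[t_F>\frac12]\big]$. By Lemma \ref{lem:design}(a) this is a Riemann sum, equal to $\frac{20}{11}\pm O(\delta)\ge1$. We run Algorithm \ref{alg:theta} on $\mu^*$ and $x^*$, and return
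\[
\hat\ell=\beta^{-1}\big(\hat\Theta+\Phi[\chi'(t_F)f^0(S_F)]\big).
\]
If $M\ge2kn$, then Lemma \ref{lem:theta} and Jensen's inequality give
\[
\E[(\hat\ell-\ln\mu(x))^2]\lesssim \frac{2kn}M+nM^{-11}\E[B^2]\lesssim \frac nM .
\]

Take $h=\max\{11,\lceil14/\gamma\rceil\}$. Let $R$ be the least power of two with $M=R^h\ge C(n/\eps^2)^{1+1/h}$, for a large enough constant $C$. Then $M\ge2kn$, and the error is at most $\eps^2$. The expected cost is $\lesssim M^{1+11/h}=O((n/\eps^2)^{1+13/h})$, and hence it is $O((n/\eps^2)^{1+\gamma})$.

The procedures of Section \ref{sec:forward} use one round of queries, and the procedure of Section \ref{sec:K} uses three. All the calls to them can be made in parallel. \qed

\section{The design and the main identity}\label{sec:design}

\subsection{Proof of Lemma \ref{lem:design}}

\paragraph{Construction} Let $\alpha=1/(40r)$, so that $\delta=\alpha R^{-h-1}$. We use $2r$ \emph{counters}, each with $(h+1)\log_2R$ \emph{digits}. The $j$th digit of a counter owns an interval of length $\alpha2^{-j}$. Denote the interval of digit $g$ by $I_g$. The total length is less than $1/20$, so we can place these intervals disjointly in $[0.9,1]$. An integer $8r\le k<30r$ and bits $z=(z_g)$ determine the set
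\[
F=[0,\theta+k\alpha]\ \cup\bigcup_{g:\,z_g=1}I_g .
\]

For $1\le\ell\le h+1$, \emph{level} $\ell$ consists of the digits, in all counters, with $(\ell-1)\log_2R<j\le\ell\log_2R$. The \emph{total} of the level is the length of its chosen intervals, in units of $\alpha R^{-\ell}$. It is a nonnegative integer smaller than $2rR$.

Write $z^A=\prod_{g\in A}z_g$. Consider the functions $z^A\cdot\one[\text{the total is }j]$ of the bits of one level, for all $j$ and all $|A|\le r$. There are at most $2rR(2r\log_2R+1)^r\lesssim R$ of them. By Carath\'eodory's theorem, some distribution $\nu$ with support size $\lesssim R$ gives each of them the same expectation as the uniform distribution does.

To sample from $\Phi$, draw $k$ uniformly, and draw the levels independently from $\nu$. Factoring over the levels gives the following property, which also holds when some of the levels are fixed.
\begin{quote}
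$(\star)$\quad If $|A|\le r$, then $z^A$ times any function of the level totals has the same expectation as it would have with uniform bits.
\end{quote}

\paragraph{Parts (a) and (b)} By $(\star)$, the law of $t_F$ is the same as with uniform bits. With uniform bits, $k\alpha$ plus the first counter is uniform on $\delta\mathbb Z\cap[0.2,0.75)$. The other counters add an independent multiple of $\delta$ in $[0,0.05)$. This proves (a) and the claimed range of $t_F$.

For (b), a stratum fixes $k$ and the first $\ell$ levels, and $F_0$ sets the other digits to zero. These other digits have total length less than $2r\alpha R^{-\ell}\le R^{-\ell}$.

\paragraph{Part (c)} Let $\ell$ be the least integer with $R^\ell\ge dR^2$. Then $R^{\ell+1}<dR^4\le|\omega|\le\pi/\delta<R^{h+2}$, so $\ell\le h$. It suffices to prove the bound conditioned on one stratum. From now on $z$ denotes the digits of the levels after $\ell$. Their total length $\tau$ is at most $1/(dR^2)$.

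We extend $v_F^{\otimes d}$ to complex $z$ with $|z_g|\le R$. Let $t_0=t_{F_0}$ and $e_0=\one_{F_0}-t_0$, and put
\[
t(z)=t_0+\sum_gz_g|I_g|,\qquad e(z)=e_0+\sum_gz_g(\one_{I_g}-|I_g|),\qquad V(z)=\left(\frac{e(z)}{\sqrt{t(z)(1-t(z))}}\right)^{\otimes d}.
\]
On this polydisc $|t(z)-t_0|\le R\tau$, so $t(z)(1-t(z))$ is within $2/(dR)$ of $\sigma_{t_0}^2\ge\frac5{36}$. The function $e(z)-e_0$ has squared norm at most $R^2\tau$, and its inner product with $e_0$ is at most $R\tau$ in absolute value. Hence $\|e(z)\|^2\le\sigma_{t_0}^2+2/d$. It follows that $V$ is holomorphic on the polydisc, with $\|V(z)\|=O(1)$.

Fix a Boolean $z$ and apply Cauchy's estimates to $\zeta\mapsto V(\zeta z)$ on $|\zeta|\le R$. They show that $V(z)$ is within $O(R^{-r})$ of its Taylor polynomial of degree $r$. That polynomial has $\lesssim1$ monomials, and each coefficient has norm $O(1)$. So it remains to bound $|\E[e^{\ii\omega t(z)}z^A]|$ for $|A|\le r$.

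By $(\star)$ we may take the bits to be uniform. The expectation then factors over the counters, and at least $r$ counters are disjoint from $A$. The remaining digits of such a counter give a uniform element of $\{0,\delta,\dots,(R^{h+1-\ell}-1)\delta\}$. Since $|\omega\delta|\le\pi$, the corresponding factor is at most
\[
\frac1{R^{h+1-\ell}\,|\sin(\omega\delta/2)|}\le\frac{\pi R^\ell}{\alpha|\omega|}\le\frac\pi{\alpha R}
\]
in absolute value. The product is therefore $O(R^{-r})=O(M^{-20})$. \qed

\subsection{Proof of Lemma \ref{lem:identity}}

Fix $x$ and $\theta$, so that only the labels are random. Let $g_A(t)=\chi(t)\hat f_t(A)$, and let $g(t)$ be the vector of all the $g_A(t)$.

\paragraph{The error in coordinates} Differentiate $\hat f_t(A)=\sigma_t^{|A|}\E_{\pi_t}[\partial_Af]$ using Russo's formula. The result is the $A$th coefficient, in the $t$-biased basis, of $\mathsf A_tf$, where
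\[
\mathsf A_t=\sum_i\partial_i+\frac{1-2t}{2t(1-t)}\,\Nop_t .
\]
By \eqref{eq:split}, $\mathsf A_tf=(H+D+\Nop_tf/(2t))/(1-t)$. Using Lemma \ref{lem:noise} to expand $\mathcal C(F)$, we obtain
\begin{equation}\label{eq:err}
\Theta'-\Theta=\sum_A\Phi\left[\Big(g_A'(t_F)-\int_{u_0}^{u_1}\frac{|A|e^{-u|A|}}{\eta_u}\sum_qc_q\,g_A(t_F+q\eta_u)\,du\Big)\prod_{i\in A}v_F(\lambda_i)\right].
\end{equation}

On $I$, the operator $\mathsf A_t$ and each of its derivatives in $t$ have norm $O(n)$ with respect to the supremum norm. The differentiation rule above holds for any function in place of $f$. Iterating it and using Parseval's identity gives $\|g^{(j)}(t)\|_2=O(n^jB)$ for $j\le r+2$. Since $g$ is smooth and compactly supported, we can write $g(t)=\int\tilde g(\omega)e^{\ii\omega t}\,d\omega$, with
\begin{equation}\label{eq:decay}
\|\tilde g(\omega)\|_2\le CB\min\{1,(n/|\omega|)^{r+2}\}.
\end{equation}
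We will also use that $\pi/\delta\ge nR$.

\paragraph{The empty set} By Lemma \ref{lem:design}(a), the term $A=\emptyset$ of \eqref{eq:err} equals $\frac{20}{11}\delta\sum_jg_\emptyset'(\theta+j\delta)$. Since $\int g'_\emptyset=0$, Poisson summation and \eqref{eq:decay} bound it by
\[
C\sum_{j\ne0}\frac{|j|}{\delta}\,|\tilde g_\emptyset(2\pi j/\delta)|=O(BnR^{-r}).
\]

\paragraph{The other sets} For $d\ge1$ define
\[
\Xi_d(\omega)=\big\|\Phi[e^{\ii\omega t_F}v_F^{\otimes d}]\big\|\le1,\qquad
\mathfrak m_d(\omega)=\ii\omega-\int_{u_0}^{u_1}\frac{de^{-ud}}{\eta_u}\sum_qc_qe^{\ii q\omega\eta_u}\,du .
\]
Every $v_F$ has mean zero. So the terms of \eqref{eq:err} for different sets $A$ are orthogonal as functions of the labels, and this remains true at each frequency. By Minkowski's inequality, their sum has $L^2$ norm at most
\begin{equation}\label{eq:mink}
\int\|\tilde g(\omega)\|_2\cdot\max_{1\le d\le n}|\mathfrak m_d(\omega)|\,\Xi_d(\omega)\,d\omega .
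\end{equation}

The $c_q$ come from a truncated series for the logarithm, so $|\sum_qc_qe^{\ii qy}-\ii y|\le C|y|\min\{1,|y|^r\}$ for real $y$. In particular $|\mathfrak m_d(\omega)|\le C|\omega|$. If $|\omega|\le dR^4$, then $|\omega\eta_u|\le ud/R$, and therefore
\[
|\mathfrak m_d(\omega)|\le|\omega|\Big(du_0+e^{-u_1}+C\int_0^\infty de^{-ud}(ud/R)^r\,du\Big)=O(|\omega|M^{-20}).
\]
If $dR^4\le|\omega|\le\pi/\delta$, then $\Xi_d(\omega)\lesssim M^{-20}$ by Lemma \ref{lem:design}(c). So the maximum in \eqref{eq:mink} is $\lesssim|\omega|M^{-20}$ whenever $|\omega|\le\pi/\delta$. By \eqref{eq:decay}, these frequencies contribute $\lesssim Bn^2M^{-20}$, and the higher ones contribute $O(Bn^2R^{-r})$.

Squaring and averaging over $x$ gives $\E[(\Theta-\Theta')^2]\lesssim n^6M^{-40}\le1/M$. \qed

\section{Estimating the sums over free coordinates}\label{sec:forward}

\subsection{A variance bound}

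Let $Y^0,Y^1,\dots$ be independent samples from $\mu^{x,S}$. For $j\ge1$ define
\[
U_j(y)=|\{i:Y_i^1=\dots=Y_i^j\ne y_i\}|,\qquad\Delta_j=U_j(x)-U_j(Y^0).
\]
Since $-\ln p=\sum_{j\ge1}(1-p)^j/j$, every $y$ in the support of $\mu^{x,S}$ satisfies
\begin{equation}\label{eq:series}
G(y,S)=-\sum_{j\ge1}\frac1j\,\E_{Y^1,\dots,Y^j}[U_j(y)].
\end{equation}

\begin{lemma}\label{lem:breg}
Let $j\ge1$ and $\psi(p)=e^{-jp}/j$. For all $p,p'\in[0,1]$, both $e^{-jp}(p'-p)^2$ and $p'\big((1-p')^j-(1-p)^j\big)^2$ are at most $C\,\Br_\psi(p',p)$.
\end{lemma}
\begin{proof}
Let $z=j|p'-p|$ and $\underline p=\min\{p,p'\}$. We have
\[
|(1-p')^j-(1-p)^j|\le(1-\underline p)^{j-1}\min\{1,z\}\le e^{1-j\underline p}\min\{1,z\}.
\]
If $p'\ge p$, then $\Br_\psi(p',p)=\frac{e^{-jp}}j(e^{-z}-1+z)\ge\frac{e^{-jp}}{3j}\min\{z,z^2\}$. The first claim follows from $\min\{z,z^2\}\ge j(p'-p)^2$. The second follows from $p'e^{-jp}\le(1+z)/j$ and $(1+z)\min\{1,z^2\}\le2\min\{z,z^2\}$.

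If $p'\le p$, then $\Br_\psi(p',p)=\frac{e^{-jp}}j(e^z-1-z)$. This is at least $\frac{e^{-jp}}{2j}z^2$, which gives the first claim. It is also at least $\frac{e^{-jp'}}{4j}\min\{1,z^2\}$, which gives the second because $p'e^{-jp'}\le1/j$.
\end{proof}

\begin{lemma}\label{lem:delta}
For a random pinning, $\E[\Delta_j^2]\le Cn/j$.
\end{lemma}
\begin{proof}
Condition on $t$, $S$ and $x_S$. Then $x,Y^0,\dots,Y^j$ are independent samples from the same distribution. Let $\Sigma$ be its covariance matrix on the coordinates outside $S$. Up to a term that does not depend on $y$, we have $U_j(y)=\sum_{i\notin S}a_iy_i$. Here $a_i$ is $1$ if $Y^1_i,\dots,Y_i^j$ are all zero, $-1$ if they are all one, and $0$ otherwise. With $\bar a$ the conditional mean of $a$, the conditional second moment of $\Delta_j$ is twice
\[
\bar a^{\top}\Sigma\,\bar a+\sum_{i,k\notin S}\Sigma_{ik}\Cov(a_i,a_k).
\]
We bound the expectations of the two terms separately. In both we use the function $\psi$ of Lemma \ref{lem:breg}, whose range has length at most $1/j$.

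\emph{The second term.} Let $\rho_{ik}$ be the correlation coefficient of bits $i$ and $k$; constant bits contribute nothing. Expanding $a_i$ and $a_k$ in their product bases gives $\Cov(a_i,a_k)=\sum_{\emptyset\ne A\subseteq[j]}\rho_{ik}^{|A|}\hat a_i(A)\hat a_k(A)$. Hence $|\Cov(a_i,a_k)|\le|\rho_{ik}|\sqrt{\E[a_i^2]\E[a_k^2]}$, as in \cite{Wit75}. Also $|\Sigma_{ik}|=|\rho_{ik}|\sqrt{\Sigma_{ii}\Sigma_{kk}}$. By the AM--GM inequality, the term is at most
\[
\sum_{i,k\notin S}\rho_{ik}^2\,\Sigma_{ii}\,\E[a_i^2],\qquad\text{where}\quad\E[a_i^2]\le\sum_ve^{-jm_{i,v}(x,S)}.
\]
Each diagonal summand is at most $\sum_vm_{i,v}e^{-jm_{i,v}}\le2/j$. For $k\ne i$ and either value of $v$, the quantity $\rho_{ik}^2\Sigma_{ii}$ is the conditional mean of $(m_{i,v}(x,S\cup k)-m_{i,v}(x,S))^2$. By Lemma \ref{lem:breg} and Lemma \ref{lem:pin}(a), the sum over $k$ has expectation $O(1/j)$ for each $i$.

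\emph{The first term.} Let $g_i=(1-p_i(x,S))^j$. The term is the conditional variance of $\sum_{i\notin S}g_i$. We have
\[
\sum_i(s_i-t)g_i=(1-t)\sum_{i\in S}g_i-t\sum_{i\notin S}g_i,
\]
and the sum over $i\in S$ is determined by the conditioning. Since $t\ge\frac14$, the expectation of the term is at most $16\,\E[(\sum_i(s_i-t)g_i)^2]$. We bound this by Lemma \ref{lem:loo}.

First, $\E[g_i^2]=\sum_v\E[m_{i,v}(1-m_{i,v})^{2j}]\le1/j$. Next, write $p'_v=m_{i,v}(x,S\cup k)$ and $p_v=m_{i,v}(x,S\setminus k)$. Averaging over $x_i$ gives
\[
\E[(\partial_kg_i)^2]=\sum_v\E\big[p_v'\big((1-p_v')^j-(1-p_v)^j\big)^2\big].
\]
By Lemma \ref{lem:breg} and Lemma \ref{lem:pin}(a) again, the sum of this over $k\ne i$ is $O(1/j)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:D}}

The procedure draws $j\ge1$ with probability $1/(j(j+1))$. If $j\le M^{10}$, it makes $j+1$ queries and returns $-(j+1)\Delta_j$. Otherwise it returns $0$. Its expected cost is $\sum_{j\le M^{10}}1/j\lesssim1$. Its second moment is at most $2\sum_{j\le M^{10}}\E[\Delta_j^2]\lesssim n$, by Lemma \ref{lem:delta}.

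By \eqref{eq:series}, its conditional mean is $D(S)$ with both series cut after $M^{10}$ terms. The inequality $e^{-z}\le z^{-1/2}$ gives $\sum_{j>M^{10}}(1-p)^j/j\le2M^{-5}p^{-1/2}$. Since $\E[1/p_i]\le2$, and $Y^0$ is distributed like $x$, the bias has $L^2$ norm $O(nM^{-5})=O(M^{-4})$. \qed

\subsection{Proof of Lemma \ref{lem:H}}

Let $W_j$ be the number of coordinates on which $Y^1,\dots,Y^j$ all agree. A bar will denote the expectation over these samples, as a function of $S$. We have $W_1=n$ and $W_{j+1}=W_j-U_j(Y^{j+1})$. Summation by parts in \eqref{eq:series} gives
\[
H(S)=-n+\sum_{j\ge2}\frac{\bar W_j(S)}{j(j-1)} .
\]
The term $-n$ needs no queries, and dropping the terms with $j>M$ changes $H$ by at most $n/M$. We group the other terms as
\[
Z_N=\sum_{N<j\le2N}\frac{W_j}{j(j-1)}\in\Big[0,\frac nN\Big],\qquad N=1,2,4,\dots,M/2 .
\]
One evaluation of $Z_N$ costs $2N$ queries. Let $c(t)=\chi(t)/(1-t)$, which is bounded and Lipschitz. There are only $\log_2M$ groups, so it suffices to estimate each $\Phi[c(t_F)\bar Z_N(S_F)]$ within the stated cost and error. We need two facts.

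First, resampling one of $Y^1,\dots,Y^j$ changes $W_j$ by a copy of $\Delta_{j-1}$. For a random pinning, the Efron--Stein inequality and Lemma \ref{lem:delta} give $\E[(W_j-\bar W_j)^2]\le Cn$. By the triangle inequality,
\begin{equation}\label{eq:Z1}
\E[(Z_N-\bar Z_N)^2]\le Cn/N^2 .
\end{equation}

Second, $\bar W_j$ is a convex function of the marginals of $\mu^{x,S}$. Hence $\bar Z_N$ is a nonnegative submartingale along increasing sets. So $\zeta(t)=\E_{x,\,S\sim\pi_t}[\bar Z_N(S)^2]\in[0,n^2/N^2]$ is nondecreasing, and for $F_0\subseteq F$,
\begin{equation}\label{eq:Z2}
\E\big[(\bar Z_N(S_F)-\bar Z_N(S_{F_0}))^2\big]\le\zeta(t_F)-\zeta(t_{F_0}).
\end{equation}

We use the strata of Lemma \ref{lem:design}(b), for the least $\ell$ with $R^\ell\ge M/N$. From a stratum of probability $P$, draw $\lceil PM/N\rceil$ independent sets $F$, and evaluate $c(t_F)Z_N$ once at each $S_F$. Return the sum over the strata of $P$ times the empirical mean. There are $\lesssim RM/N$ strata, so the cost is $\lesssim MR$.

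Given $x$, $\theta$ and the labels, this estimate is unbiased. Its conditional variance is at most $N/M$ times the average variance within a stratum. Let $\tau=R^{-\ell}\le N/M$. Comparing each evaluation with the value at $F_0$, we bound the mean squared error by
\[
\frac NM\,\E\big[\big(c(t_F)Z_N-c(t_{F_0})\bar Z_N(S_{F_0})\big)^2\big]
\le\frac{CN}M\Big(\frac n{N^2}+\frac{n^2\tau^2}{N^2}+\E[\zeta(t_F)-\zeta(t_F-\tau)]\Big),
\]
where $F\sim\Phi$, and we used \eqref{eq:Z1} and \eqref{eq:Z2}. Since $t_F$ has density at most $2$, the last expectation is at most $2\tau n^2/N^2$. The bound is thus $O(n/M+n^2/M^2)=O(n/M)$. \qed

\section{Estimating $K$}\label{sec:K}

In this section $a$ ranges over the $O(\log M)$ \emph{scales} $\frac18,\frac1{16},\dots,M^{-10}$.

\subsection{A decomposition into scales}

For $w\ge0$ let
\[
\varphi(w)=\frac{2(w^2\ln w^2-w^2+1)}{1+w^2}.
\]
Then $0\le\varphi(w)\le2+4\max\{0,\ln w\}$ and $\varphi(1)=0$. Moreover $\varphi'(w)=4w(\ln w^2+w^2-1)/(1+w^2)^2$, which gives
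\begin{equation}\label{eq:phi}
|\varphi'(w)|\le16(1-w)\ \text{ for }w\le1,\qquad|w\varphi'(w)|\le16(1-1/w)\ \text{ for }w\ge1 .
\end{equation}

Given $t$, a point $y$, a set $T$ and a coordinate $i$, we define a random variable $\Gamma_i$ for each scale. For $a=\frac18$, let $T'=T$ and $\Gamma_i=\ln p_i(y,T)$. For $a\le\frac1{16}$, proceed as follows.
\begin{enumerate}
\item Obtain $T'$ from $T$ by adding each other coordinate independently with probability $a/(1-t-a)$. This maps $\pi_{t+a}$ to $\pi_{t+2a}$.
\item With probability $\frac12$ set $Z=y$. Otherwise draw $Z\sim\mu^{y,T\setminus i}$.
\item Let $p=p_i(y,T)$, $p'=m_{i,y_i}(Z,T')$, $w=\sqrt{p'/p}$ and $\Gamma_i=-\varphi(w)$.
\end{enumerate}
Let $\kappa_i^a(y,T)$ be the expectation of $\Gamma_i$; we suppress its dependence on $t$. It does not depend on whether $i\in T$. Since $|\Gamma_i|\le2+2\ln(1/p_i(y,T))$, all its fixed moments are $O(1)$ when $y\sim\mu$ is independent of $T$.

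Let $y\sim\mu$, and condition on $T$, $T'$ and $y_{T\cup i}$. Denote by $\nu$ the law of a fresh sample from $\mu^{y,T\setminus i}$, restricted to $T'\setminus i$. By Bayes' rule, $y_{T'\setminus i}$ has density $w^2$ with respect to $\nu$, and so $Z_{T'\setminus i}$ has density $(1+w^2)/2$. Since $\E_\nu[w^2]=1$, under this conditioning we get
\begin{equation}\label{eq:kl}
\E[\Gamma_i]=-\E_\nu[w^2\ln w^2]=\E[\ln p_i(y,T)-\ln p_i(y,T')].
\end{equation}

\begin{lemma}\label{lem:scales}
Let $(t,S)$ be a random pinning and let $Y\sim\mu^{x,S}$. Let $T_a\sim\Noise(S;t\to t+a,u_a)$, where $u_a=L(t+a)-L(t)$. Then, up to an error of $L^2$ norm $O(M^{-3})$,
\[
K_t(S)=\sum_a\E\Big[\sum_i(s_i-t)\,\kappa_i^a(Y,T_a)\ \Big|\ x,t,S\Big].
\]
\end{lemma}
\begin{proof}
Couple the sets into a chain $S\subseteq T_{M^{-10}}\subseteq\dots\subseteq T_{1/8}$, in which $T_{2a}$ is obtained from $T_a$ as in Step 1. Because $S\subseteq T_a$, conditioning on $x$, the sets and $Y_{T_a\cup i}$ leaves $Y$ with the law $\mu^{Y,T_a\cup i}$. So \eqref{eq:kl} applies, and the sum over the scales telescopes to $\E[\sum_i(s_i-t)\ln p_i(Y,T_{M^{-10}})\mid x,t,S]$.

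Replacing $T_{M^{-10}}$ by $S$ turns this into $K_t(S)$. These two sets differ with probability $O(nM^{-10})$, and $Y\sim\mu$ is independent of both. The error therefore has norm $O(n\sqrt{nM^{-10}})=O(M^{-3})$.
\end{proof}

\subsection{One scale, on the free coordinates}

\begin{lemma}[\textsf{Estimate-scale}]\label{lem:local}
There is a procedure that receives $(a,t,y,T)$, makes $\lesssim1$ queries in expectation, and returns a number $\hat\kappa_i$ for each $i\notin T$. If $t$ is uniform in $I$, and $T\sim\pi_{t+a}$ and $y\sim\mu$ are independent given $t$, then for every $i$,
\[
\E\big[\one[i\notin T]\,\hat\kappa_i^2\big]\lesssim a,\qquad
\E\big[\one[i\notin T]\,(\E[\hat\kappa_i\mid t,y,T]-\kappa_i^a(y,T))^2\big]\lesssim aM^{-10}.
\]
\end{lemma}
\begin{proof}
The procedure draws $T'$, and for $a\le\frac1{16}$ also $Z$. A single $Z$ serves all $i\notin T$, since for these $T\setminus i=T$. For each power of two $N\le M^{10}$, we define estimates $\Gamma_{i,N}$ of $\Gamma_i$ for all $i\notin T'$, using at most $2N$ further queries. They will satisfy $\Gamma_{i,1}=0$ and
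\begin{equation}\label{eq:level}
\E\big[\one[i\notin T']\,(\Gamma_{i,N}-\Gamma_i)^2\big]\lesssim a/N .
\end{equation}

Given these estimates, choose each $N\in\{2,4,\dots,M^{10}\}$ with probability $1/N$, and return
\[
\hat\kappa_i=N\,(\Gamma_{i,N}-\Gamma_{i,N/2})\cdot\frac{\one[i\notin T']}{\Pr[i\notin T'\mid i\notin T]} .
\]
With the remaining probability return zeros. The expected cost is $O(\log M)$. The denominator is at least $\frac12$, so \eqref{eq:level} gives the second moment bound. The expectation over $N$ telescopes to $\Gamma_{i,M^{10}}$, and $\Gamma_i$ is independent of the event $i\notin T'$. So \eqref{eq:level} also gives the bias bound.

\emph{The estimates.} Let $\rho=\sqrt{40\ln M/N}$ and $b=\sqrt{p_i(y,T)}$. Let $\hat b$ be the square root of the frequency of the value $y_i$ in coordinate $i$, among $N$ samples from $\mu^{y,T}$. For $a=\frac18$, set $\Gamma_{i,N}=2\ln\min\{1,\hat b+\rho\}$.

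For smaller $a$, let $b'=\sqrt{p'}$, and define $\hat b'$ in the same way from $N$ samples of $\mu^{Z,T'}$. Set $\Gamma_{i,N}=-\varphi(\tilde w)$, where
\[
\tilde w=\begin{cases}
(\hat b'-\rho)/(\hat b+\rho)&\text{if }\hat b'>\hat b+2\rho,\\
(\hat b'+\rho)/(\hat b-\rho)&\text{if }\hat b'<\hat b-2\rho,\\
1&\text{otherwise.}
\end{cases}
\]
In both cases $\Gamma_{i,1}=0$, and always $|\Gamma_{i,N}|\lesssim1$.

\emph{The bad event.} Let $p_*=M^{-40}$. Call the outcome bad if $b^2<p_*$, or $|\hat b-b|>\rho$, or $|\hat b'-b'|>\rho$. The Kullback--Leibler divergence between Bernoulli distributions with means $q$ and $p$ is at least $(\sqrt q-\sqrt p)^2$. So by the Chernoff bound, each of the last two events has probability at most $2e^{-N\rho^2}=2M^{-40}$. The first has probability at most $2p_*$. By Cauchy--Schwarz, bad outcomes contribute $\lesssim M^{-20}\le a/N$ to \eqref{eq:level}.

\emph{The good event.} For $a=\frac18$ the error is at most $4\rho/b$, and \eqref{eq:level} follows from $\E[1/b^2]\le2$.

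For smaller $a$, the number $\tilde w$ lies between $1$ and $w=b'/b$. We claim that $\ln(w/\tilde w)\le4\rho/b$ if $w\ge1$, and that $\tilde w-w\le8\rho/b$ if $w<1$.
\begin{itemize}
\item If $\tilde w=1$, then $|b'-b|\le4\rho$, which gives both claims.
\item If $\tilde w>1$, then its denominator is in $[b,b+2\rho]$, and its numerator is at least $\max\{b,b'-2\rho\}$. Each of them changes the logarithm by at most $2\rho/b$.
\item If $\tilde w<1$, we may assume $\rho\le b/4$, as otherwise the claim is trivial. Then $\tilde w-w\le\frac{b'+2\rho}{b-2\rho}-\frac{b'}b\le8\rho/b$.
\end{itemize}
Together with \eqref{eq:phi}, the claim gives
\[
(\Gamma_{i,N}-\Gamma_i)^2\le\frac{C\rho^2}{p}\cdot\frac{(w-1)^2}{\max\{1,w^2\}} .
\]
Given $T$, $T'$ and $y_T$, the bit $y_i$ takes a value $v$ with probability $p=m_{i,v}(y,T)$. After that, $Z_{T'\setminus i}$ has density $(1+w^2)/2\le\max\{1,w^2\}$ with respect to $\nu$. These two factors cancel the two denominators. So the good outcomes contribute at most
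\[
C\rho^2\sum_v\E\Big[\one[m_v\ge p_*]\,\big(\sqrt{m_v'/m_v}-1\big)^2\Big],\qquad m_v=m_{i,v}(y,T),\quad m_v'=m_{i,v}(y,T').
\]

Let $\psi(p)=-\ln(p+p_*)$, whose range on $[0,1]$ has length $\lesssim1$. Put $z=m_v'/m_v-1$ and $z_*=(m_v'-m_v)/(m_v+p_*)$. If $m_v\ge p_*$, then $|z|\le2|z_*|$, and so
\[
(\sqrt{1+z}-1)^2\le\min\{|z|,z^2\}\le4\min\{|z_*|,z_*^2\}\le16\big(z_*-\ln(1+z_*)\big)=16\,\Br_\psi(m_v',m_v).
\]
By Lemma \ref{lem:pin}(b), the contribution is $\lesssim\rho^2a\lesssim a/N$. This proves \eqref{eq:level}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:K}}

\begin{algo}[\textsf{Estimate-$K$}, on input $(x,t,S)$]~
\begin{enumerate}
\item Draw $Y\sim\mu^{x,S}$.
\item For each scale $a$ and each $1\le q\le r$:
\begin{enumerate}
\item Draw $T\sim\Noise(S;\,t\to t+a,\;u_a+qa/R)$.
\item Run \textsf{Estimate-scale} on $(a,t,Y,T)$.
\item Let $X_{a,q}=\sum_{i\notin T}\xi_i\hat\kappa_i$, where $\xi_i=(s_i-t)/\Pr[i\notin T\mid s_i]$.
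\end{enumerate}
\item Return $\sum_a\sum_{q=1}^r(-1)^{q+1}\binom rqX_{a,q}$.
\end{enumerate}
\end{algo}

The expected cost is $\lesssim1$. There are three rounds: one for $Y$, one for the points $Z$, and one for the frequencies. The output is a combination of $\lesssim1$ variables $X_{a,q}$ with bounded coefficients.

\paragraph{The second moment} Since $x\sim\mu$, the point $Y$ has law $\mu$ and is \emph{independent of} $(t,S,T)$. The procedure \textsf{Estimate-scale} sees only $(a,t,Y,T)$. Therefore, given $t$, $Y$, $T$ and all the $\hat\kappa_i$, the bits $s_i$ are still independent, and each has its conditional law given $t$ and whether $i\in T$. For $i\notin T$, Bayes' rule and Lemma \ref{lem:noise} give, under this conditioning,
\[
\E[\xi_i]=\frac{\E_{\pi_t}[s_i-t]}{1-t-a}=0,\qquad
\E[\xi_i^2]\le\frac1{(1-t-a)\min_s\Pr[i\notin T\mid s_i=s]}\le\frac{CR}a .
\]
All cross terms in $X_{a,q}^2$ thus vanish in expectation. By Lemma \ref{lem:local}, $\E[X_{a,q}^2]\lesssim n\cdot(R/a)\cdot a=nR$.

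\paragraph{The bias} First replace each $\hat\kappa_i$ by $\kappa_i^a(Y,T)$. By Lemma \ref{lem:local} and the bound on $\E[\xi_i^2]$, this changes $\E[X_{a,q}\mid x,t,S]$ by $\lesssim n\sqrt{RM^{-10}}\le M^{-3}$ in $L^2$ norm.

The function $\kappa_i^a(y,T)$ does not depend on whether $i\in T$. So for every $y$,
\[
\E_T\big[\one[i\notin T]\,\xi_i\,\kappa_i^a(y,T)\mid S\big]=(s_i-t)\,\E_T[\kappa_i^a(y,T)\mid S].
\]
Fix $y$, $t$, $a$ and $i$, and apply Lemma \ref{lem:noise} to $\kappa_i^a(y,\cdot)$. The combination $\sum_q(-1)^{q+1}\binom rq\E_T[\,\cdot\mid S]$ multiplies a coefficient of degree $d$ by
\[
\sum_{q=1}^r(-1)^{q+1}\binom rqe^{-(u_a+qa/R)d}=e^{-u_ad}\big(1-(1-e^{-ad/R})^r\big).
\]
The set $T_a$ of Lemma \ref{lem:scales} multiplies it by $e^{-u_ad}$. Since $u_a\ge2a$, the two multipliers differ by at most $e^{-2ad}(ad/R)^r=O(R^{-r})$, uniformly in $d$. By Parseval's identity, the resulting functions of $S$ differ in $L^2(\pi_t)$ by $O(R^{-r})$ times the norm of $\kappa_i^a(y,\cdot)$ in $L^2(\pi_{t+a})$.

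Now take $y=Y$, which is independent of $S$, and sum over $i$ and $a$. The total difference has $L^2$ norm $\lesssim nM^{-20}$, and taking the conditional expectation given $(x,t,S)$ does not increase it. By Lemma \ref{lem:scales}, the bias has $L^2$ norm $\lesssim M^{-3}$. \qed

\section{Applications}\label{sec:apps}

\subsection{Counting from sampling}

\begin{theorem}\label{th:count}
For every $\gamma>0$ there is an algorithm with the following guarantee, for some $Q=O_\gamma((n/\eps^2)^{1+\gamma})$. Let $W:\{0,1\}^n\to[0,\infty)$ have a positive sum $\mathcal Z$, and let $\mu=W/\mathcal Z$. Suppose that the algorithm can sample every feasible pinning of $\mu$ within total variation distance $1/(16Q)$. Then, using at most $Q$ samples and one evaluation of $W$, it outputs a number in $(1\pm\eps)\mathcal Z$ with probability at least $3/4$.
\end{theorem}
\begin{proof}
Draw $x\sim\mu$, apply Theorem \ref{th:main} with accuracy $\eps/8$, and output $W(x)e^{-\hat\ell}$. Let $Q$ be $16$ times the bound on the expected number of samples, and abort if more than $Q$ are requested.

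With exact samples, we abort with probability at most $1/16$, and $|\hat\ell-\ln\mu(x)|>\eps/2$ has probability at most $1/16$. Otherwise the output is in $(1\pm\eps)\mathcal Z$. The approximate samples can be coupled with exact ones, except with probability $1/16$.
\end{proof}

The same holds over $[q]^n$ if the sampler can restrict each coordinate to a subset of $[q]$. Writing the symbols in binary replaces $n$ by $n\lceil\log_2q\rceil$.

\subsection{Learning histograms}

\begin{theorem}\label{th:hist}
For every $\gamma>0$, using $O_\gamma((n^2/\eps^5)^{1+\gamma})$ subcube queries in expectation, one can output a distribution that is $\eps$-close in total variation to a relabeling of $\mu$ with probability at least $2/3$. Every label-invariant property can be $\eps$-tested within the same bound.
\end{theorem}
\begin{proof}
Let $\Lambda_\mu$ be the law of $\ln\mu(x)$ for $x\sim\mu$. Let $\mathcal W$ be the transportation metric on laws over $\mathbb R$ with cost $\min\{1,|a-b|\}$. We claim that any distribution $\nu$ is within $\mathcal W(\Lambda_\mu,\Lambda_\nu)$ of a relabeling of $\mu$.

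Let $(\ln P,\ln P')$ be any coupling of $\Lambda_\mu$ and $\Lambda_\nu$. The number of points with $\mu$-mass above $s$ is $\E[\one[P>s]/P]$, and similarly for $\nu$. Matching the points in sorted order therefore gives total variation distance at most
\[
\frac12\,\E\int_0^\infty\left|\frac{\one[P>s]}P-\frac{\one[P'>s]}{P'}\right|ds=\E\left[1-\frac{\min\{P,P'\}}{\max\{P,P'\}}\right]\le\E\big[\min\{1,|\ln P-\ln P'|\}\big].
\]
This proves the claim.

Let $\eps'=\eps/30$. Draw $x\sim\mu$, apply Theorem \ref{th:main} with accuracy $\eps'$, and round the result to the nearest point of $\eps'\mathbb Z\cap[-n-\ln(1/\eps')-1,0]$. The value $\ln\mu(x)$ falls below this grid with probability at most $\eps'$. So the law of the rounded value is within $3\eps'$ of $\Lambda_\mu$ in the metric $\mathcal W$.

The grid has $m=O((n+\ln(1/\eps'))/\eps')$ points. The empirical law $\hat\Lambda$ of $\lceil m/\eps'^2\rceil$ repetitions is within expected total variation distance $\eps'$ of the true one. Hence $\mathcal W(\hat\Lambda,\Lambda_\mu)\le12\eps'$ with probability at least $2/3$. Output a distribution $\nu$ that minimizes $\mathcal W(\Lambda_\nu,\hat\Lambda)$ up to $\eps'$. Then $\mathcal W(\Lambda_\mu,\Lambda_\nu)\le25\eps'\le\eps$. The cost is $O(m\eps^{-2}(n/\eps^2)^{1+\gamma})$, which is within the stated bound.

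To test a property, learn with accuracy $\eps/2$, and accept if $\nu$ is $\eps/2$-close to the property.
\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{theorem}\label{th:lower}
Let $\eps>0$ be sufficiently small. Suppose that for every $\mu$, an algorithm outputs a value in $(1\pm\eps)\mu(x)$ with probability at least $3/5$, over $x\sim\mu$ and its own run. Then on some $\mu$ it makes $\Omega(n/\eps^2)$ subcube queries in expectation. In particular, this holds for $(\eps,c)$-estimation with $c\le1/10$.
\end{theorem}
\begin{proof}
Let $\mu$ be a product distribution whose means are independent and uniform in $[\frac13,\frac23]$. Let $x\sim\mu$ and $q_i=\Pr_{z\sim\mu}[z_i=x_i]$. Then $x$ is uniform, and the $q_i$ are independent of $x$ and of each other, with density $6q$ on $[\frac13,\frac23]$. For a product distribution, a subcube query can be simulated with one unconditional sample. Stop the algorithm after $Q$ queries, where $Q$ is $100$ times its worst expected cost. It still succeeds with probability at least $0.59$.

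Let $\mu'$ be the product distribution with parameters $q_i'=q_i+2\eps/n$. Then
\[
\frac{\mu'(x)}{\mu(x)}\ge\Big(1+\frac{3\eps}n\Big)^n>\frac{1+\eps}{1-\eps},
\]
so no output is correct for both $\mu$ and $\mu'$. The laws of the vectors $q$ and $q'$ are $O(\eps)$-close in total variation. Hence, when run on $\mu'$, the algorithm is correct for $\mu'$ with probability at least $0.59-O(\eps)$.

The Kullback--Leibler divergence between $Q$ samples of $\mu$ and $Q$ samples of $\mu'$ is $O(Qn(\eps/n)^2)$. By Pinsker's inequality, even when run on $\mu$, the algorithm is correct for $\mu'$ with probability at least $0.59-O(\eps)-O(\sqrt{Q\eps^2/n})$. This probability is at most $0.41$, and so $Q=\Omega(n/\eps^2)$.
\end{proof}

\begin{thebibliography}{CCKLW21}

\bibitem[Ada25]{Ada25} T. Adar. Tight simulation of a distribution using conditional samples. arXiv:2506.18444.

\bibitem[AFL25]{AFL25} T. Adar, E. Fischer and A. Levi. Optimal mass estimation in the conditional sampling model. arXiv:2503.12518.

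\bibitem[AFFGW25]{AFFGW25} K. Anand, W. Feng, G. Freifeld, H. Guo and J. Wang. Approximate counting for spin systems in sub-quadratic time. arXiv:2306.14867.

\bibitem[AKB04]{AKB04} A. Ashikhmin, G. Kramer and S. ten Brink. Extrinsic information transfer functions: model and erasure channel properties. \emph{IEEE Trans. Inform. Theory}, 2004.

\bibitem[BC18]{BC18} R. Bhattacharyya and S. Chakraborty. Property testing of joint distributions using conditional samples. \emph{ACM Trans. Comput. Theory}, 2018.

\bibitem[BE02]{BE02} O. Bousquet and A. Elisseeff. Stability and generalization. \emph{J. Mach. Learn. Res.}, 2002.

\bibitem[CCKLW21]{CCKLW21} C. Canonne, X. Chen, G. Kamath, A. Levi and E. Waingarten. Random restrictions of high dimensional distributions and uniformity testing with subcube conditioning. \emph{SODA}, 2021.

\bibitem[CCLZ26]{CCLZ26} X. Chen, Z. Chen, K. Liu and X. Zhang. Subquadratic counting via perfect marginal sampling. arXiv:2604.02235.

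\bibitem[CFGM16]{CFGM16} S. Chakraborty, E. Fischer, Y. Goldhirsh and A. Matsliah. On the power of conditional samples in distribution testing. \emph{SIAM J. Comput.}, 2016.

\bibitem[CPS25]{CPS25} X. Chen, S. Patel and R. Servedio. A mysterious connection between tolerant junta testing and agnostically learning conjunctions. arXiv:2504.16065.

\bibitem[CRS15]{CRS15} C. Canonne, D. Ron and R. Servedio. Testing probability distributions using conditional samples. \emph{SIAM J. Comput.}, 2015.

\bibitem[DF91]{DF91} M. Dyer and A. Frieze. Computing the volume of convex bodies: a case where randomness provably helps. In \emph{Probabilistic Combinatorics and its Applications}, AMS, 1991.

\bibitem[Gil08]{Gil08} M. Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.}, 2008.

\bibitem[GLYYZ26]{GLYYZ26} H. Guo, H. Liu, X. Yang, Y. Yin and Y. Zhang. Optimal simulated annealing for partition function estimation. arXiv:2609.20337.

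\bibitem[JVV86]{JVV86} M. Jerrum, L. Valiant and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.}, 1986.

\bibitem[KMP25]{KMP25} G. Kumar, K. Meel and Y. Pote. Distance estimation for high-dimensional discrete distributions. \emph{AISTATS}, 2025. arXiv:2308.04264.

\bibitem[Mas93]{Mas93} J. Massey. Minimal codewords and secret sharing. \emph{6th Joint Swedish--Russian Workshop on Information Theory}, 1993.

\bibitem[Mon08]{Mon08} A. Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommunications}, 2008.

\bibitem[Nis01]{Nis01} H. Nishimori. \emph{Statistical Physics of Spin Glasses and Information Processing}. Oxford University Press, 2001.

\bibitem[NP24]{NP24} S. Nadimpalli and S. Patel. Optimal non-adaptive tolerant junta testing via local estimators. arXiv:2404.13502.

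\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PTXZ26]{PTXZ26} E. Price, K. Tian, Z. Xun and Y. Zhu. Total variation distance estimation in autoregressive models. arXiv:2607.19510.

\bibitem[RG15]{RG15} C.-H. Rhee and P. Glynn. Unbiased estimation with square root convergence for SDE models. \emph{Oper. Res.}, 2015.

\bibitem[RT12]{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem[\v SVV09]{SVV09} D. \v Stefankovi\v c, S. Vempala and E. Vigoda. Adaptive simulated annealing: a near-optimal connection between sampling and counting. \emph{J. ACM}, 2009.

\bibitem[Wit75]{Wit75} H. Witsenhausen. On sequences of pairs of dependent random variables. \emph{SIAM J. Appl. Math.}, 1975.

\end{thebibliography}

\end{document}
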